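\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lr}{\mathcal L_r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\sign}{sign}

\title[Central plus compact operators]{A non-atomic Banach lattice on which every operator is central plus compact}
\author{Claude}
\date{Autonomous unpublished manuscript}

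\begin{document}

\begin{abstract}
We construct a reflexive Banach lattice $X$ of measurable functions on $[0,1]$ on which every bounded operator is a multiplication operator plus a compact operator. Consequently, every projection on $X$ is a compact perturbation of a band projection, and the band projection of the regular operators onto the centre is an algebra homomorphism. No infinite dimensional complemented subspace of $X$ has an unconditional basis. In particular, we answer in the negative the question of whether every reflexive Banach lattice contains a disjoint sequence with complemented span.
\end{abstract}

\maketitle

\section{Introduction}

Two classes of operators are present on every Banach lattice $X$. One is the ideal $\cK(X)$ of compact operators. The other is the \emph{centre} $Z(X)$, formed by the operators $T$ with $\pm T\le cI_X$ for some $c$. On a space of measurable functions, the central operators are the multiplications $M_h$ by bounded functions $h$. When $X$ is Dedekind complete, $Z(X)$ is a projection band in the Banach lattice algebra $\Lr(X)$ of regular operators.

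Mu\~noz-Lahoz and Tradacete \cite{MT} investigated how the band projections of $\Lr(X)$ interact with the product, and what they reveal about $X$. They proved that all of these projections are inner, that is, built from band decompositions of $X$, exactly when $X$ is atomic and order continuous. For an order continuous lattice which is not atomic, their example of a non-inner projection is the one onto the centre. On the classical function spaces its kernel $Z(X)^\perp$ is very large. It contains weighted composition operators, convolutions with singular measures, and positive projections onto spans of disjoint sequences. One might expect a non-atomic lattice always to carry some non-compact operator unrelated to the centre. We show that this is false, even if non-regular operators are allowed.

\begin{thm}\label{thm:main}
Let $2<q<\infty$. There is a separable reflexive Banach lattice $X$, which is an ideal of $L_1[0,1]$ containing $L_2[0,1]$ and satisfies a lower $q$-estimate, such that every bounded operator $T$ on $X$ can be written uniquely as
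\[
T=M_h+K,\qquad h\in L_\infty[0,1],\quad K\in\cK(X).
\]
Moreover, $\|h\|_{L_\infty}\le\|T\|$.
\end{thm}

For this lattice, the band $Z(X)^\perp$ coincides with the algebra ideal of compact regular operators, and every projection differs from a band projection by a compact operator (Corollary~\ref{cor:centre}). The theorem also settles a question from the work of Flores, Hern\'andez, Spinu, Tradacete and Troitsky (see \cite{FHSTT} and the survey \cite{FHT}): does every reflexive Banach lattice contain a positive disjoint sequence whose closed span is complemented? In $X$, no unconditional basic sequence has a complemented span (Corollary~\ref{cor:compl}). The geometry of the example is in a sense the best possible, because such a lattice can have neither non-trivial type nor cotype $2$ (Remark~\ref{rem:sharp}).

Let us recall the closest earlier results. Gowers and Maurey \cite[Theorem 29]{GM} showed that every operator on the atomic lattice of Gowers \cite{G} is diagonal plus strictly singular; see \cite{AA} for recent work on this space and its convexifications. Koszmider \cite{Ko} and Plebanek \cite{Pl} obtained non-separable $C(K)$ spaces on which every operator is a multiplication plus a weakly compact operator. Passing from such perturbations to compact ones is a well-known difficulty (see \cite{AS}). It was overcome by Argyros and Haydon \cite{AH}, and later by Motakis \cite{Mo} for diagonal operators, in $\mathcal L_\infty$-spaces with conditional bases, which do not come with a lattice structure.

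A bounded sequence of functions can fail to be compact by concentration or by oscillation. We deal with concentration through a coding in the tradition of \cite{MR,G}. In those constructions, producing a vector of prescribed weight out of a given sequence changes the norm by an uncontrolled factor. Here the weight of a vector is read from the distribution of its mass, and every weight can be reached at a bounded cost. The sets of distributions that we use come from the solution of the distortion problem by Odell and Schlumprecht \cite{OS}. Our use of a tree of weights to control spreading models is related to \cite{AM}. The lattice $X$ is then defined by a diagonal construction as in \cite{DFJP}, with parameters chosen so that its norm resembles a multiple of the $L_1$ norm over long ranges of scales. This allows Riesz products, a classical tool for operators on $L_1$ (compare \cite{Ro}), to turn oscillation into concentration.

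Section~\ref{sec:construction} contains the construction. In Section~\ref{sec:disjoint} we prove that a concentrating sequence cannot dominate one lying in a disjoint band. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:operators}, and its consequences are collected in Section~\ref{sec:consequences}.

Scalars are real; the complex version of Theorem~\ref{thm:main} follows by complexification. Unexplained terminology can be found in \cite{AB,LT,MN}.

\section{Construction of the Banach lattice}\label{sec:construction}

\subsection{Almost disjoint sets of probability vectors}

Let $\Pi$ be the set of finitely supported probability vectors on $\N$. We write $u(I)=\sum_{i\in I}u(i)$ for $I\subseteq\N$, and $u<v$ if $\max\supp u<\min\supp v$. Vectors or sets ordered in this way are called \emph{successive}. The following is a variant of the asymptotic sets of \cite{OS}. The proof adapts the arguments of \cite{S,OS}; we include it because we need the precise form of (a)--(c).

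\begin{prop}\label{prop:weights}
Let $(\delta_k)$ be positive numbers. There are subsets $\cF_1\supseteq\cF_2\supseteq\cdots$ and $\cA_1,\cA_2,\ldots$ of $\Pi$, and integers $L_j$ and $n_k$, with the following properties.
\begin{enumerate}
\item[(a)] Any $L_j$ successive members of $\Pi$ have a convex combination in $\cF_j$.
\item[(b)] If $u_1<u_2<\cdots$ and $u_j\in\cF_j$ for all $j$, then for each $k$ the average of some $n_k$ of these vectors belongs to $\cA_k$.
\item[(c)] The support of each $b\in\cA_l$ splits into successive sets $I$, called \emph{parts}, with $b(I)\le\delta_l$. For all $k>l$ and $a\in\cA_k$, some part $I$ satisfies $(a\wedge b)(\N\setminus I)\le\delta_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\varphi(t)=\log_2(t+1)$. Schlumprecht's norm \cite{S} is the lattice norm on $c_{00}$, lying between the $\ell_\infty$ and $\ell_1$ norms, which satisfies
\[
\|z\|_S=\max\Big\{\|z\|_{\ell_\infty},\ \sup_{t\ge2}\frac{|z|_t}{\varphi(t)}\Big\},
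\qquad |z|_t=\sup_{I_1<\cdots<I_t}\sum_{h=1}^t\|\chi_{I_h}z\|_S,
\]
where the $I_h$ are intervals. Let $\cF_j$ consist of those $u\in\Pi$ for which there are $z,f\ge0$, supported in $\supp u$, with
\[
\|z\|_S\le1,\qquad |z|_j\le2,\qquad\|f\|_{S^*}\le1,\qquad\|u-zf\|_{\ell_1}\le1/j.
\]
We call $(z,f)$ a witness for $u$.

\emph{Proof of (a).} We may assume $j\ge2$. By Lozanovskii's theorem \cite{Lo}, each $u\in\Pi$ factors as $u=z_uf_u$, where $z_u,f_u\ge0$ have the same support as $u$ and $\|z_u\|_S=\|f_u\|_{S^*}=1$. Put $H(u)=-\sum u\log f_u$. If $f\ge0$ and $\|f\|_{S^*}\le1$, Jensen's inequality gives $\sum u\log(f/f_u)\le\log\sum z_uf\le0$, so $H(u)\le-\sum u\log f$. For $v_1<\cdots<v_L$ in $\Pi$, the choice $f=\varphi(L)^{-1}\sum f_{v_i}$ yields
\[
H\Big(\frac1L\sum v_i\Big)\le\frac1L\sum H(v_i)+\log\varphi(L).
\]
Let $\eta=1/(4j^2)$ and $L_j=j^d$, where $d$ is so large that $\log\varphi(j^d)\le d\eta$. The average of $L_j$ successive vectors can be formed in $d$ stages, averaging consecutive groups of $j$ vectors at each stage. At some stage the mean value of $H$ increases by at most $\eta$. Hence there are convex combinations $v_1<\cdots<v_j$ of the given vectors whose average $u$ satisfies $H(u)\le\frac1j\sum H(v_i)+\eta$.

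Let $z=\frac1j\sum z_{v_i}$ and $f=f_u$. Then $\|z\|_S\le1$ and $|z|_j\le(2j-1)/j$. Also,
\[
\sum u\log\frac{zf}{u}=\frac1j\sum H(v_i)-H(u)\ge-\eta,
\]
so $\sum\sqrt{uzf}\ge e^{-\eta/2}$ by Jensen's inequality. As $\sum zf\le1$, we get $\|\sqrt u-\sqrt{zf}\|_{\ell_2}^2\le\eta$, and then $\|u-zf\|_{\ell_1}\le2\sqrt\eta=1/j$. Thus $u\in\cF_j$.

\emph{An estimate for averages.} Call $z_1<\cdots<z_n$ in the unit ball of $S$ \emph{tame} if, for each $t\ge2$, we have $|z_i|_t\le2\sqrt{\varphi(t)}$ for all but at most one $i$. Let $g(n)$ be the supremum of $\|\sum z_i\|_S$ over tame sequences of length $n$. Since $g$ is subadditive, $\alpha=\lim g(n)/n$ exists. We claim that $\alpha=0$.

Fix $\eps>0$ and $t_0\ge2$, and take $C\ge0$ with $g(n)\le(\alpha+\eps)n+C$ for all $n$. Let $z$ be the sum of a tame sequence of length $n$. If $t\ge t_0$, then $|z|_t/\varphi(t)\le1+2n/\sqrt{\varphi(t_0)}$. If $t<t_0$, then $|z|_t\le(\alpha+\eps)n+t_0(C+2)$, because an interval cuts at most two of the $z_i$. Therefore
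\[
\alpha\le\max\big\{2/\sqrt{\varphi(t_0)},\ (\alpha+\eps)/\varphi(2)\big\}.
\]
Since $\varphi(2)>1$, the claim follows.

\emph{Proof of (b) and (c).} Choose $1=n_0<n_1<\cdots$ so that the numbers $\gamma_k=2/n_k+\sqrt{2g(n_k)/n_k}$ satisfy $n_{k-1}\gamma_k\le\delta_k$. Let $\cA_k$ consist of the averages $a=\frac1{n_k}\sum_{i=1}^{n_k}u_i$ where $k<u_1<\cdots<u_{n_k}$ and $u_i\in\cF_{j_i}$, with
\[
n_k\le j_1\le j_2\le\cdots,\qquad j_{i+1}\ge\max\{n_{d_i},2^{d_i^2}\},\qquad d_i=\max\supp u_i.
\]
Then (b) is clear.

Let $a$ be as above, with witnesses $(z_i,f_i)$. We have $|z_i|_t\le2$ for $t\le j_i$, and $|z_i|_t\le d_i\le\sqrt{\varphi(t)}$ for $t\ge j_{i+1}$. So $(z_i)$ is tame. Put $z'=\frac1{n_k}\sum z_i$ and $f'=\sum f_i$, so that $\|a-z'f'\|_{\ell_1}\le1/n_k$. If $u\in\cF_{n_k}$ has the witness $(z,f)$, then
\[
\sum (z'f')\wedge(zf)\le\Big(\sum z'f\Big)^{1/2}\Big(\sum zf'\Big)^{1/2}
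\le\big(\|z'\|_S\,|z|_{n_k}\big)^{1/2}\le\sqrt{2g(n_k)/n_k}.
\]
Hence $(a\wedge u)(\N)\le\gamma_k$ whenever $a\in\cA_k$ and $u\in\cF_{n_k}$.

Now let $b=\frac1{n_l}\sum u_i\in\cA_l$. Its parts will be the sets $\supp u_i$, which have measure $1/n_l\le\delta_l$. Let $a\in\cA_k$ with $k>l$, and let $i_0$ be the first index with $\max\supp u_{i_0}>k$ (if there is none, $a\wedge b=0$). For $i<i_0$ we have $a\wedge u_i=0$, and for $i>i_0$ we have $u_i\in\cF_{n_k}$. So $a\wedge b$ has mass at most $n_l\gamma_k\le\delta_k$ outside $\supp u_{i_0}$.
\end{proof}

\subsection{Terms and tests}

Fix $2<s<q$ and an integer $\kappa$ with $\kappa^{1/2-1/s}\ge640$. For $k\in\N$ define, in this order, positive numbers $\eps_k,\theta_k,m_k,\eta_k,\lambda_k,\delta_k$ by
\begin{gather*}
\eps_k=2^{-k-1},\qquad \theta_k^{1-2/q}k^{2/q}=2^{-k},\qquad m_k=\lceil k^2/\theta_k^2\rceil,\\
\eta_k=2^{-k}/m_k,\qquad\lambda_k^{-\eps_k}=\eta_k,\qquad(q\lambda_k\delta_k)^{(q-s)/q^2}=\eta_k^2.
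\end{gather*}
Note that $\eta_k\downarrow0$ and $\lambda_k\uparrow\infty$. We apply Proposition~\ref{prop:weights} to this sequence $(\delta_k)$.

For the coding, assign to each $k\in\N$ an integer $0\le\pi(k)<k$ and a finite union $\Omega_k$ of dyadic subintervals of $[0,1]$. We do this so that every pair formed by a non-negative integer and such a union equals $(\pi(k),\Omega_k)$ for infinitely many $k$. Put $\pi(0)=0$, and write $l\prec k$ if $l=\pi^j(k)$ for some $1\le j<\kappa$.

Let $r_1=1$ and $r_n=16^n4^{r_{n-1}}$ for $n\ge2$. On $L_1=L_1[0,1]$ consider the equivalent lattice norms
\[
\rho_n(x)=2^n\inf\Big\{\big(\|x'\|_{L_1}^2+r_n^{-1}\|x''\|_{L_2}^2\big)^{1/2}: x=x'+x''\Big\}.
\]
Each $\rho_n$ satisfies a lower $2$-estimate with constant one, since $L_1$ and $L_2$ do.

Let $V$ be the vector lattice of finitely non-zero sequences $y=(y(n))$ in $L_1$, viewed as functions on $\N\times[0,1]$. For a Borel set $E\subseteq\N\times[0,1]$ we write $Ey=\chi_Ey$. The set $\pos E$ of \emph{positions} of $E$ is its projection to $\N$, and $\pos y=\{n:y(n)\ne0\}$. The symbol $<$ and the word successive refer to positions. Subsets of $\N$ and functions on $\N$ are regarded as subsets of, and functions on, $\N\times[0,1]$.

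Given $N\colon V\to[0,\infty)$ and $a\in\cA_k$, put
\[
N^{k,a}(y)=\inf\Big\{N(w^{-\eps_k}y): w\colon\N\to(0,\infty),\ \sum_na(n)w(n)\le1\Big\}.
\]
Roughly speaking, $N^{k,a}$ ignores the part of $y$ which is not distributed like $a$.

\begin{defi}
\emph{Terms} are the functions on $V$ generated by the following rules.
\begin{enumerate}
\item[(T0)] If $A\subseteq[0,1]$ is a non-empty Borel set, $y\mapsto\rho_n(\chi_Ay(n))$ is a term with support $\{n\}\times A$.
\item[(T1)] If $N_1,\ldots,N_d$ are terms with disjoint supports, $(\sum N_j^q)^{1/q}$ is a term.
\item[(T2)] If $N_1,\ldots,N_d$ are terms with successive supports, $(\sum N_j^s)^{1/s}$ is a term.
\item[(T3)] Let $N_0,\ldots,N_d$ be terms, $d\ge1$, let $k_i\prec k_j$ for $1\le i<j\le d$, and let $a_j\in\cA_{k_j}$. Suppose that, for $1\le j\le d$,
\[
\supp N_0\cup\cdots\cup\supp N_{j-1}\subseteq[1,k_j]\times\Omega_{k_j}\quad\text{and}\quad k_j<\supp N_j.
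\]
Then $\frac12\big(N_0^2+\sum_{j=1}^d(N_j^{k_j,a_j})^2\big)^{1/2}$ is a term, called \emph{special}.
\end{enumerate}
In (T1)--(T3) the $N_j$ are the \emph{children} of the new term, whose support is the union of their supports. A \emph{test} with \emph{label} $k$ is a function $N^{k,a}$, where $N$ is a term with $k<\supp N$ and $a\in\cA_k$. Its support is $\supp N$.
\end{defi}

A term is always considered together with the finite tree of subterms that produced it, with the root on top. In (T3) the children are successive, and $d\le\kappa$.

\begin{lem}\label{lem:terms}
Terms and tests are lattice seminorms. Every term $N$ satisfies $N(y)\le\sum_n\rho_n(y(n))$. If $E$ meets $\supp N$, there is a term $N'$ with support $E\cap\supp N$ such that $N'(y)\ge N(Ey)$ for all $y$.
\end{lem}

\begin{proof}
Multiplication by a positive function on $\N$ only rescales the values of the leaves. So a term or test may be viewed as a monotone, positively homogeneous function of the vector $\xi$ of values of its leaves. Put $1/p_n=1/2+2^{-n}$. We show by induction that, for a term with all positions at least $n$, this function is a $p_n$-convex seminorm with constant one. This property survives decreasing the exponent, and taking $\ell_2$-, $\ell_s$- and $\ell_q$-sums. In (T3) every label is at least $\min\pos(\supp N_0)$. Hence it suffices to prove that $N^{k,a}$ is $p_k$-convex if $N$ is $p_{k+1}$-convex.

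Write $p=p_k$, $\bar p=p_{k+1}$ and $\eps=\eps_k=1/p-1/\bar p$. Suppose that $N(w_j^{-\eps}\xi_j)\le c_j$ for $j=1,2$, where $\sum aw_j\le1$, $c_j>0$ and $c_1^p+c_2^p=1$. Let $w=c_1^pw_1+c_2^pw_2$ and $\zeta_j=(c_j^pw_j)^{-\eps}\xi_j$. By H\"older's inequality,
\[
w^{-\eps}(\xi_1^p+\xi_2^p)^{1/p}\le(\zeta_1^{\bar p}+\zeta_2^{\bar p})^{1/\bar p}.
\]
Since $N(\zeta_j)^{\bar p}\le c_j^p$, we obtain $N^{k,a}((\xi_1^p+\xi_2^p)^{1/p})\le1$, as required. As $p_n\ge1$ and the leaves are lattice seminorms, the first assertion follows.

If $y$ has the single position $n$, then $N(y)\le\rho_n(y(n))$ by induction. Indeed, for (T1) we use the lower estimate of $\rho_n$, and in (T2) and (T3) only one child contributes. The triangle inequality gives the second assertion.

For the last one, intersect the support of each leaf with $E$ and delete the subterms whose support becomes empty. In each special term, let the first surviving child play the role of $N_0$, and if it is the only survivor, replace the term by this child. Since $N^{k,a}\le N$, these changes do not decrease the value.
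\end{proof}

Define $\|y\|=\sup N(y)$, where $N$ ranges over all terms. By Lemma~\ref{lem:terms}, this is a lattice norm on $V$, and
\begin{gather}
\max_n\rho_n(y(n))\le\|y\|\le\sum_n\rho_n(y(n)),\label{eq:trivial}\\
\sum_t\|E_ty\|^q\le\|y\|^q\quad\text{for disjoint sets }E_t,\label{eq:lowq}\\
\sum_t\|E_ty\|^s\le\|y\|^s\quad\text{for successive sets }E_t.\label{eq:lows}
\end{gather}
Taking $w$ constant on $I\subseteq\N$ and small elsewhere, we see that
\begin{equation}\label{eq:testsmall}
N^{k,a}(Iy)\le a(I)^{\eps_k}\|y\|.
\end{equation}

Let $N$ be any lattice seminorm on $V$ and let $y\ne0$. The Hahn--Banach theorem, applied to $c\mapsto N(cy)$ on $\R^{\pos y}$, provides $\mu\in\Pi$ supported in $\pos y$ with
\begin{equation}\label{eq:shape}
N(cy)\ge N(y)\sum_n\mu(n)|c(n)|\qquad\text{for all }c\colon\N\to\R.
\end{equation}
When $N=\|\cdot\|$ we call $\mu$ a \emph{control} for $y$. In this case \eqref{eq:lowq} gives, as in \cite{Pi},
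\begin{equation}\label{eq:control}
\|Iy\|^q\le\big(1-(1-\mu(I))^q\big)\|y\|^q\le q\,\mu(I)\|y\|^q\qquad(I\subseteq\N).
\end{equation}

\subsection{The lattice $X$}

For $x\in L_1$ and a finite set $I\subseteq\N$, let $J_Ix\in V$ equal $x$ at the positions in $I$ and zero elsewhere. We define
\[
\|x\|_X=\sup_I\|J_Ix\|,\qquad X=\{x\in L_1:\|x\|_X<\infty\}.
\]
We have $\sum_{j>n}2^jr_j^{-1/2}\le2^{-r_n}$. So \eqref{eq:trivial} and the definition of $\rho_n$ give, for all $n\in\N$ and $g\in L_\infty$,
\begin{gather}
\|x\|_X\le2^{n+1}\|x\|_{L_1}+2^{-r_n}\|x\|_{L_2},\label{eq:U}\\
\int|xg|\le2^{-n}\big(\|g\|_{L_\infty}+\sqrt{r_n}\,\|g\|_{L_2}\big)\|x\|_X.\label{eq:L}
\end{gather}
In particular $L_2\subseteq X$, $\|x\|_{L_1}\le\|x\|_X$, and the unit ball of $X$ is uniformly integrable. The norm of $X$ is lower semicontinuous on $L_1$, so $X$ is a Banach lattice, and it is an ideal of $L_1$. By \eqref{eq:lowq} it satisfies a lower $q$-estimate. Hence it is order continuous, and the dyadic step functions are dense in it. We write $P_A=M_{\chi_A}$ for its band projections.

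By \eqref{eq:lows}, for $x\in X$ the limit $Jx=\lim_nJ_{[1,n]}x$ exists in the completion of $V$. The map $J$ is a linear isometry.

\section{Sequences in disjoint bands}\label{sec:disjoint}

This section is devoted to the main property of the norm of $V$.

\begin{thm}\label{thm:nodom}
Let $A\subseteq[0,1]$ be a Borel set. Let $x_i,y_i\in V$ be vectors of norm one such that $x_i$ vanishes outside $\N\times A$, $y_i$ vanishes on $\N\times A$, and $x_1+y_1<x_2+y_2<\cdots$. Then there is no constant $C$ such that
\[
\Big\|\sum c_iy_i\Big\|\le C\Big\|\sum c_ix_i\Big\|\qquad\text{for all }c\in c_{00}.
\]
\end{thm}

Three lemmas precede the proof. For $K\subseteq\N$ put
\[
[y]_K=\sup\Big(\sum_tN_t^{k_t,a_t}(y)^q\Big)^{1/q}.
\]
The supremum is over finite families of tests with disjoint supports and labels in $K$, in which each label $k$ occurs at most $m_k$ times. This is a lattice seminorm with $[y]_K\le\|y\|$, and it is monotone and subadditive in $K$. The first lemma says that different labels detect almost disjoint portions of a vector.

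\begin{lem}\label{lem:orth}
Let $y\in V$ with $\|y\|\le1$, and let $n\in\N$.
\begin{enumerate}
\item[(a)] If $K_1,\ldots,K_R\subseteq(n,\infty)$ are pairwise disjoint, then $\min_i[y]_{K_i}\le R^{-1/q}+2^{1-n}$.
\item[(b)] Let $l>n$ and $b\in\cA_l$. If $\|Iy\|\le\eta$ for all $I\subseteq\N$ with $b(I)\le1/\lambda_l$, then $[y]_{(n,\infty)\setminus\{l\}}\le\eta+2^{1-n}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $y\neq0$. Let $\mu$ be a control for $y$. For $a\in\cA_k$ let
\[
C(k,a)=\{i\in\supp a:\mu(i)\le\lambda_ka(i)\}.
\]
The complement of this set has $a$-measure at most $1/\lambda_k$. By \eqref{eq:testsmall}, a test with support $E$ satisfies $N^{k,a}(y)\le\|(E\cap C(k,a))y\|+\eta_k$.

By a \emph{$K$-family} we mean a finite family of disjoint Borel sets $E_t\subseteq C(k_t,a_t)\times[0,1]$ with labels $k_t\in K$, in which each $k$ occurs at most $m_k$ times. Since $\sum_{k>n}m_k\eta_k=2^{-n}$, for $K\subseteq(n,\infty)$ we have
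\begin{equation}\label{eq:core}
[y]_K\le2^{-n}+\sup\Big\{\Big(\sum_t\|E_ty\|^q\Big)^{1/q}:(E_t)\text{ is a $K$-family}\Big\}.
\end{equation}

We claim that, if $b\in\cA_l$, $C=C(l,b)$ and $(E_t)$ is an $(l,\infty)$-family, then
\begin{equation}\label{eq:overlap}
\Big(\sum_t\|(E_t\cap C)y\|^q\Big)^{1/q}\le\eta_l.
\end{equation}
Let $I_t$ be the part of $b$ that Proposition~\ref{prop:weights}(c) associates with $a_t$. On $C(k_t,a_t)\cap C$ we have $\mu\le\lambda_{k_t}(a_t\wedge b)$. Thus, by \eqref{eq:control},
\[
\|((E_t\cap C)\setminus I_t)y\|\le(q\lambda_{k_t}\delta_{k_t})^{1/q}\le\eta_{k_t}^2.
\]
On the other hand, let $I$ range over the parts of $b$. By \eqref{eq:lowq}, \eqref{eq:lows} and \eqref{eq:control},
\[
\sum_t\|(E_t\cap C\cap I_t)y\|^q\le\sum_I\|(C\cap I)y\|^q\le\max_I\|(C\cap I)y\|^{q-s}\le(q\lambda_l\delta_l)^{(q-s)/q}=\eta_l^{2q}.
\]
So the left side of \eqref{eq:overlap} is at most $\sum_{k\ge l}m_k\eta_k^2\le\eta_l$.

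(a) Choose a $K_i$-family $\mathcal E_i$ for each $i$. For a member $E$ of one of them, obtain $E'$ by removing from $E$ the members of all the families that have a smaller label. Members with equal labels belong to the same family, so all the sets $E'$ are pairwise disjoint. Hence $\sum_{E\in\mathcal E_i}\|E'y\|^q\le1/R$ for some $i$. We use the triangle inequality in $\ell_q$, and apply \eqref{eq:overlap} once for each removed set. This gives
\[
\Big(\sum_{E\in\mathcal E_i}\|Ey\|^q\Big)^{1/q}\le R^{-1/q}+\sum_{l>n}m_l\eta_l=R^{-1/q}+2^{-n}.
\]
Now (a) follows from \eqref{eq:core}.

(b) Let $C=C(l,b)$ and let $(E_t)$ be a family with labels in $(n,\infty)\setminus\{l\}$. By hypothesis and \eqref{eq:lowq}, $(\sum_t\|(E_t\setminus C)y\|^q)^{1/q}\le\eta$. The sets $E_t\cap C$ with $k_t>l$ are handled by \eqref{eq:overlap}. If $k_t<l$, then \eqref{eq:overlap}, applied to $a_t$ and the one-member family $\{C\}$, gives $\|(E_t\cap C)y\|\le\eta_{k_t}$. Altogether,
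\[
\Big(\sum_t\|E_ty\|^q\Big)^{1/q}\le\eta+\eta_l+\sum_{n<k<l}m_k\eta_k\le\eta+2^{-n},
\]
and \eqref{eq:core} applies again.
\end{proof}

The next lemma gives an upper $\ell_s$-estimate for vectors which special terms cannot connect.

\begin{lem}\label{lem:basic}
Let $n<D_1<\cdots<D_m$ be Borel sets with finitely many positions, where $2^n\ge6m\kappa$. Let $K_1,\ldots,K_m\subseteq\N$ satisfy the following condition.
\begin{enumerate}
\item[$(*)$] Let $i<i'$ and $n<k<\max\pos D_i$. Suppose that either $k'=k$, or else $k\prec k'$ and $D_i$ meets $\N\times\Omega_{k'}$. Then $k\in K_i$ or $k'\in K_{i'}$.
\end{enumerate}
If $y_i\in V$ vanishes outside $D_i$ for each $i$, then
\[
\Big\|\sum y_i\Big\|\le3\Big(\sum\|y_i\|^s\Big)^{1/s}+6\kappa\sum[y_i]_{K_i}.
\]
\end{lem}

\begin{proof}
Let $y=\sum y_i\ne0$. By Lemma~\ref{lem:terms}, it suffices to estimate $N(y)$ for a term $N$ supported in $\bigcup D_i$. The numbers $c_i=\max\pos D_i+\frac12$, $1\le i<m$, will be called cuts. A subterm \emph{crosses} a cut if it has positions on both sides of it. The \emph{depth} of a subterm is the number of special terms strictly above it.

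Let $\cG$ be a set of special subterms, all of depth $e$ and all crossing the same cut. Their supports are disjoint. If $v\in V$ vanishes outside the union of these supports, then
\begin{equation}\label{eq:cut}
N(v)\le2^{-e}\Big(\sum_{G\in\cG}G(v)^q\Big)^{1/q}.
\end{equation}
Indeed, every subterm above a member of $\cG$ crosses the cut, and a term of type (T2) or (T3) has at most one child crossing it. So on the way from $\cG$ to the root only $\ell_q$-sums combine different members, while each special term contributes a factor of at most $\frac12$.

For a special subterm as in (T3) and $1\le j\le d$, we say that its \emph{$j$-th link} has label $k_j$, \emph{head} $\supp N_j$ and \emph{tail} $F=\supp N_0\cup\cdots\cup\supp N_{j-1}$. The link is \emph{heavy} if $\|Fy\|>\theta_{k_j}\|y\|$, and \emph{light} otherwise. If $F_t$ are disjoint subsets of $[1,k]\times[0,1]$, then \eqref{eq:trivial} and the lower $2$-estimates of $\rho_1,\ldots,\rho_k$ give $(\sum_t\|F_ty\|^2)^{1/2}\le k\|y\|$. Hence, among links with label $k$ and disjoint tails, at most $m_k$ are heavy, and the light ones satisfy
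\begin{equation}\label{eq:light}
\Big(\sum_t\|F_ty\|^q\Big)^{1/q}\le\theta_k^{1-2/q}k^{2/q}\|y\|=2^{-k}\|y\|.
\end{equation}

Let $B$ be the union of the following sets:
\begin{enumerate}
\item the tails of the light links of special subterms that cross some cut;
\item for each $i$, the intersections of $D_i$ with the heads of the heavy links with label in $K_i$ of special subterms that cross $c_{i-1}$ or $c_i$.
\end{enumerate}
We group the links according to the cut, the depth $e\ge0$ and the index $j\le\kappa$, and apply \eqref{eq:cut} to each group. All labels in $N$ exceed $n$. So by \eqref{eq:light}, a group of the first kind contributes at most $2^{-e}2^{-n}\|y\|$ to $N(By)$. In a group of the second kind each label $k$ occurs at most $m_k$ times, so it contributes at most $2^{-e}[y_i]_{K_i}$. Summing,
\begin{equation}\label{eq:removed}
N(By)\le2m\kappa2^{-n}\|y\|+4\kappa\sum[y_i]_{K_i}\le\tfrac13\|y\|+4\kappa\sum[y_i]_{K_i}.
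\end{equation}

Put $z_i=y_i-By_i$, $z=\sum z_i$ and $\Sigma(E)=(\sum_i\|Ez_i\|^s)^{1/s}$. We prove by induction that every subterm $N'$, with support $E$, satisfies $N'(z)\le2\Sigma(E)$.

If $N'$ crosses no cut, then $E$ lies in a single $D_i$, and $N'(z)\le\Sigma(E)$. This covers the leaves. By \eqref{eq:lows}, $\Sigma^s$ is superadditive on successive sets. By \eqref{eq:lowq} and Minkowski's inequality, $\Sigma^q$ is superadditive on disjoint sets. This settles the cases (T1) and (T2).

Suppose that $N'$ is special and crosses a cut. Let $j_0$ be the largest index of a light link of $N'$, or $j_0=0$ if there is none. Then $z$ vanishes on the children before $N_{j_0}$. Let $W$ be the union of the heads of the links with $j>j_0$, all of which are heavy. We claim that $W\setminus B$ meets at most one $D_i$. Suppose that it meets $D_i$ and $D_{i'}$, with $i<i'$, in the heads of the links $j$ and $j'$, respectively. Then $j\le j'$, the term $N'$ crosses $c_i$ and $c_{i'-1}$, and $(*)$ applies to $k=k_j$ and $k'=k_{j'}$. Thus one of the two intersections was included in $B$, a contradiction. It follows that $\|Wz\|=\Sigma(W)$, and so
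\[
N'(z)\le\tfrac12N_{j_0}(z)+\|Wz\|\le\Sigma(\supp N_{j_0})+\Sigma(W)\le2\Sigma(E).
\]

In particular $N(z)\le2(\sum\|y_i\|^s)^{1/s}$. We add this to \eqref{eq:removed}, take the supremum over $N$, and rearrange.
\end{proof}

\begin{lem}\label{lem:generic}
Let $x_1<x_2<\cdots$ be a bounded sequence in $V$, let $m\in\N$ and let $\eta>0$. There is a subsequence $(x_i')$ such that
\[
\Big\|\sum_{i\in F}v_i\Big\|\le3\Big(\sum_{i\in F}\|v_i\|^s\Big)^{1/s}+\eta
\]
whenever $|F|\le m$ and $|v_i|\le|x_i'|$ for $i\in F$.
\end{lem}

\begin{proof}
We may assume $\|x_i\|\le1$. Put $\eta'=\eta/(6m\kappa)$, and let $\beta(K)$ be the limit of $[x_i]_K$ along a fixed free ultrafilter. For $G\subseteq\N$ let $\widehat G=\bigcup_{0\le j<\kappa}\pi^{-j}(G)$.

There is $n$ such that $\beta(\widehat G)<\eta'$ for all finite $G\subseteq(n,\infty)$. Otherwise, by subadditivity, we could find $j<\kappa$ and finite sets $G_1<G_2<\cdots$ with $\beta(\pi^{-j}(G_t))\ge\eta'/\kappa$ for all $t$. The sets $\pi^{-j}(G_t)$ are pairwise disjoint and their minima tend to infinity, so this contradicts Lemma~\ref{lem:orth}(a).

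We may assume $2^n\ge6m\kappa$. Choose $x_1'>n$ and put $K_1=\varnothing$. Given $x_{i-1}'$, let $K_i=\widehat G$ for $G=(n,\max\pos x_{i-1}']$, and choose a later vector $x_i'$ with $[x_i']_{K_i}<\eta'$. The sets $D_i=\pos x_i'\times[0,1]$ satisfy $(*)$, since in that condition $k'$ always belongs to $K_{i'}$. Now apply Lemma~\ref{lem:basic} to the indices in $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nodom}]
Let $\mu_i$ be a control for $x_i$. Choose a term $N_i$, with positions in $\pos y_i$, such that $N_i(y_i)\ge\frac12$. Let $\nu_i\in\Pi$ be given by \eqref{eq:shape} for $N_i$ and $y_i$. The vectors $u_i=(\mu_i+\nu_i)/2$ are successive.

\emph{Step 1: reaching a prescribed label.} Let $l\in\N$ and $0<\eta\le1$. By Lemma~\ref{lem:generic} with $m=L_j$, and Proposition~\ref{prop:weights}(a), there are $t^1<t^2<\cdots$ in $\Pi$ such that $\sum_it_i^ju_i\in\cF_j$ and the vectors $\bar x_j=\sum_i(t_i^j)^{1/s}x_i$ satisfy
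\[
\|I\bar x_j\|\le3\Big(\sum_it_i^j\|Ix_i\|^s\Big)^{1/s}+\frac\eta4\qquad(I\subseteq\N).
\]
We may use only indices $i$ with $l<x_i+y_i$. Next apply Lemma~\ref{lem:generic} to $(\bar x_j)$, with $m=n_l$ and error $\eta/4$, and then Proposition~\ref{prop:weights}(b). We obtain an average $t$ of $n_l$ of the $t^j$ such that $b=\sum t_iu_i\in\cA_l$ and $x=\sum t_i^{1/s}x_i$ satisfies
\[
\|Ix\|\le9\Big(\sum t_i\|Ix_i\|^s\Big)^{1/s}+\eta\qquad(I\subseteq\N).
\]
Thus $\|x\|\le10$. Since $s<q$, \eqref{eq:control} also gives $\|Ix\|\le9(2q\,b(I))^{1/q}+\eta$. By Lemma~\ref{lem:orth}(b) applied to $x/10$, for every $n<l$,
\begin{equation}\label{eq:pure}
[x]_{(n,\infty)\setminus\{l\}}\le9(2q/\lambda_n)^{1/q}+\eta+20\cdot2^{-n}.
\end{equation}

Let $y=\sum t_i^{1/s}y_i$ and $N=(\sum_{i\in\supp t}N_i^s)^{1/s}$. The probability vector $\nu=\sum t_i\nu_i$ satisfies $\nu\le2b$. So if $\sum bw\le1$, then \eqref{eq:shape} and Jensen's inequality give
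\[
N(w^{-\eps_l}y)\ge\sum t_iN_i(w^{-\eps_l}y_i)\ge\tfrac12\sum\nu w^{-\eps_l}\ge\tfrac12\,2^{-\eps_l}.
\]
Hence $N^{l,b}(y)\ge\frac14$.

\emph{Step 2: gaining a factor of two.} Fix $n$ and $\eta$ so that $2^n\ge6\kappa^2$ and the right side of \eqref{eq:pure} is at most $1/(6\kappa^2)$. We choose labels $n<l_1<\cdots<l_\kappa$ recursively, and let $x^j,y^j,b_j,G_j$ be the objects $x,y,b,N$ given by Step 1 for $l=l_j$. After stage $j$, the coding allows us to take $l_{j+1}>x^j+y^j$ with $\pi(l_{j+1})=l_j$, and with $\Omega_{l_{j+1}}$ as close in measure to $A^c=[0,1]\setminus A$ as we wish. By \eqref{eq:trivial}, we can thus arrange that $\Delta_{j+1}=\N\times(\Omega_{l_{j+1}}\triangle A^c)$ satisfies
\[
\|\Delta_{j+1}(x^i+y^i)\|\le\frac1{20\kappa^2}\qquad(i\le j).
\]
Let $E_i$ be the complement of $\bigcup_{j>i}\Delta_j$. Restricting $x^i$ or $y^i$ to $E_i$ changes it by at most $1/(20\kappa)$ in norm.

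The set $E_i\cap(\N\times A^c)$ is contained in $\N\times\Omega_{l_j}$ for all $j>i$. Restrict $G_i$ to this set, as in Lemma~\ref{lem:terms}. The resulting term $G_i'$ satisfies
\[
G_i'(y^i)\ge(G_i')^{l_i,b_i}(y^i)\ge\tfrac14-\tfrac1{20}=\tfrac15.
\]
The terms $G_1',\ldots,G_\kappa'$ are the children of a special term with labels $l_2,\ldots,l_\kappa$. Therefore $\|\sum y^i\|\ge\sqrt\kappa/10$.

On the other hand, $D_i=E_i\cap(\pos x^i\times A)$ misses $\N\times\Omega_{l_j}$ for all $j>i$. Put $K_i=(n,\infty)\setminus\{l_i\}$. Condition $(*)$ could only fail for $k=l_i$ and $k'=l_{i'}$, and this pair does not satisfy its hypothesis. By Lemma~\ref{lem:basic} and \eqref{eq:pure},
\[
\Big\|\sum x^i\Big\|\le\frac1{20}+30\kappa^{1/s}+1\le32\kappa^{1/s}.
\]
By the choice of $\kappa$, we have found $0\ne c\in c_{00}$ with $\|\sum c_iy_i\|\ge2\|\sum c_ix_i\|$.

\emph{Step 3: conclusion.} Suppose that a constant $C$ exists. Let $\alpha_j$ be the best constant for sequences $c$ supported in $[j,\infty)$, so that $\alpha_j\downarrow\alpha\in[1,\infty)$. Fix $j$ with $\alpha_j<4\alpha/3$. Choose successive $c^1<c^2<\cdots$, supported in $[j,\infty)$, such that $x_k'=\sum_ic_i^kx_i$ and $y_k'=\sum_ic_i^ky_i$ satisfy $\|x_k'\|=1$ and $\|y_k'\|\ge2\alpha/3$. Steps 1 and 2 apply to the sequences $(x_k')$ and $(y_k'/\|y_k'\|)$. They give $c\ne0$ with $\|\sum c_ky_k'\|\ge\frac{4\alpha}3\|\sum c_kx_k'\|$, contrary to the choice of $j$.
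\end{proof}

\section{Operators on $X$}\label{sec:operators}

We now prove Theorem~\ref{thm:main}. Call a sequence \emph{thin} if it is bounded in $X$ and tends to zero in $L_1$. By uniform integrability, bounded disjoint sequences are thin.

If $(x_i)$ is thin, then $\|J_Ix_i\|\to0$ for each finite $I$. So, after passing to a subsequence, there are intervals $I_1<I_2<\cdots$ such that
\begin{equation}\label{eq:hump}
\|Jx_i-J_{I_i}x_i\|\to0\quad\text{as fast as we wish.}
\end{equation}
The same intervals can be used for two given thin sequences. Below, $\E$ denotes the average over all choices of signs $\sigma_i=\pm1$.

\begin{lem}\label{lem:thin}
The lattice $X$ is reflexive, and every $T\in\cL(X)$ maps thin sequences to thin sequences.
\end{lem}

\begin{proof}
Let $(x_i)$ be normalized and thin. By \eqref{eq:hump} and Lemma~\ref{lem:generic}, for each $m$ there is a set $F$ of $m$ indices such that $\|\sum_{i\in F}\sigma_ix_i\|_X\le3m^{1/s}+1$ for all signs. Hence no sublattice of $X$ is lattice isomorphic to $\ell_1$. The lower $q$-estimate excludes $c_0$, so $X$ is reflexive \cite[Theorem 2.4.15]{MN}.

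If the second assertion failed, we could take $(x_i)$ with $\|Tx_i\|_{L_1}\ge\delta>0$ for all $i$. Khintchine's inequality would give
\[
\delta\sqrt{m/2}\le\E\Big\|\sum_{i\in F}\sigma_iTx_i\Big\|_{L_1}\le\|T\|(3m^{1/s}+1).
\]
This is false for large $m$, because $s>2$.
\end{proof}

\begin{lem}\label{lem:offdiag}
Let $T\in\cL(X)$, and let $(x_i)$ be a thin sequence of functions vanishing outside a Borel set $A$. Then $\|P_{A^c}Tx_i\|_X\to0$.
\end{lem}

\begin{proof}
The sequence $y_i=P_{A^c}Tx_i$ is thin by Lemma~\ref{lem:thin}. If it is not null, we may assume that both $(x_i)$ and $(y_i)$ are bounded away from zero in norm. By \eqref{eq:hump} and the principle of small perturbations, we may also assume that they are equivalent to the normalizations of $(J_{I_i}x_i)$ and $(J_{I_i}y_i)$. But $\|\sum c_iy_i\|_X\le\|T\|\,\|\sum c_ix_i\|_X$ for all $c\in c_{00}$, which contradicts Theorem~\ref{thm:nodom}.
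\end{proof}

The following lemma reduces oscillation to concentration.

\begin{lem}\label{lem:riesz}
If $R\in\cL(X)$ maps thin sequences to norm null sequences, then $R$ is compact.
\end{lem}

\begin{proof}
By the hypothesis and uniform integrability,
\[
\lim_{C\to\infty}\ \sup_{\|x\|_X\le1}\|R(x\chi_{\{|x|>C\}})\|_X=0.
\]
So it suffices to show that $R$ maps the unit ball of $L_\infty$ to a relatively compact set. If it does not, there are $\delta>0$ and a weak$^*$ null sequence $(f_i)$ in that ball with $\|Rf_i\|_X\ge\delta$ for all $i$.

Let $n\in\N$. From any subsequence we can successively select a set $F$ of $r_n$ indices such that $|\int\prod_{i\in G}f_i|\le2^{-r_n}$ for all non-empty $G\subseteq F$. The Riesz products $\Phi_\sigma=\prod_{i\in F}(1+\sigma_if_i)$ then satisfy
\[
0\le\Phi_\sigma\le2^{r_n},\qquad\|\Phi_\sigma\|_{L_1}\le2,\qquad\E(\sigma_i\Phi_\sigma)=f_i\quad(i\in F).
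\]
By \eqref{eq:U}, $\|\Phi_\sigma\|_X\le2^{n+3}$. After passing to a subsequence of $(f_i)$, one of two cases occurs.

Suppose first that $\|Rf_i\|_{L_1}\ge\delta'>0$ for all $i$. Let $g_\sigma=r_n^{-1}\sum_{i\in F}\sigma_i\sign(Rf_i)$. Then $\|g_\sigma\|_{L_\infty}\le1$ and $\E\|g_\sigma\|_{L_2}\le r_n^{-1/2}$. By \eqref{eq:L},
\[
\delta'\le\frac1{r_n}\sum_{i\in F}\|Rf_i\|_{L_1}=\E\int g_\sigma\,R\Phi_\sigma\le2\max_\sigma\|R(2^{-n}\Phi_\sigma)\|_X.
\]
Choose a maximizing $\sigma$ for each $n$. The resulting functions $2^{-n}\Phi_\sigma$ form a thin sequence whose image is not null, a contradiction.

Suppose now that $(Rf_i)$ is thin. By \eqref{eq:hump} we may assume that $\|J_{I_i}Rf_i\|\ge\delta/2$ for successive intervals $I_i$. Since $J_{I_i}Rf_i=\E(\sigma_iJ_{I_i}R\Phi_\sigma)$, \eqref{eq:lows} gives
\[
r_n(\delta/2)^s\le\E\sum_{i\in F}\|J_{I_i}R\Phi_\sigma\|^s\le(2^{n+3}\|R\|)^s.
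\]
This fails for large $n$, because $r_n$ grows faster than any exponential.
\end{proof}

The last step uses an averaging argument like the one in \cite[Section 5.1]{GM}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the statement about operators remains to be proved. For $T\in\cL(X)$ put $T_j=\sum_QP_QTP_Q$, where $Q$ ranges over the dyadic intervals of length $2^{-j}$. If $A$ is a uniformly chosen random union of these intervals, then $T_j$ is the mean of $(P_A-P_{A^c})T(P_A-P_{A^c})$, and $T-T_j$ is the mean of $4P_{A^c}TP_A$. In particular $\|T_j\|\le\|T\|$.

By reflexivity, $(T_j)$ has a cluster point $D$ in the weak operator topology, and $\|D\|\le\|T\|$. The operator $D$ commutes with $P_Q$ for every dyadic interval $Q$. So, with $h=D\chi_{[0,1]}$, we have $Dx=hx$ for dyadic step functions $x$, and by density for all $x\in X$. Thus $D=M_h$ and $\|h\|_{L_\infty}\le\|T\|$.

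Suppose that $R=T-M_h$ is not compact. By Lemma~\ref{lem:riesz}, there is a thin sequence $(x_i)$ in the unit ball with $\|Rx_i\|_X\ge\delta>0$. By Lemma~\ref{lem:thin}, $v_i=|x_i|+|Rx_i|$ tends to zero in measure. Since $X$ is order continuous and contains $L_\infty$, after passing to a subsequence there are pairwise disjoint Borel sets $B_i$ with $\|P_{B_i^c}v_i\|_X\to0$. We may therefore assume that $\|P_{B_i}RP_{B_i}\|>\delta/2$ for all $i$.

For each $i$ there is then some $j$ with $\|P_{B_i}(T-T_j)P_{B_i}\|>\delta/2$. The formula for $T-T_j$ provides $A_i\subseteq B_i$ and a unit vector $x_i'$, vanishing outside $A_i$, such that $\|P_{B_i\setminus A_i}Tx_i'\|_X>\delta/8$. The sequence $(x_i')$ is disjoint, hence thin. This contradicts Lemma~\ref{lem:offdiag} for $A=\bigcup A_i$. So $R$ is compact.

Finally, a non-zero multiplication operator is bounded below on an infinite dimensional band, so it is not compact. Hence the decomposition is unique.
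\end{proof}

\section{Band projections and complemented subspaces}\label{sec:consequences}

For $T=M_h+K$ as in Theorem~\ref{thm:main}, write $\cD(T)=M_h$. On $X$, the decomposition of an operator given by the order agrees with the one given by compactness.

\begin{cor}\label{cor:centre}
Let $X$ be the lattice constructed above.
\begin{enumerate}
\item The map $\cD$ is a contractive algebra homomorphism of $\cL(X)$ onto $Z(X)$ with kernel $\cK(X)$.
\item Every operator between two disjoint bands of $X$ is compact, and every projection on $X$ is a band projection plus a compact operator.
\item The restriction of $\cD$ to $\Lr(X)$ is the band projection onto the centre. Thus
\[
Z(X)^\perp=\Lr(X)\cap\cK(X).
\]
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) holds because $\cK(X)$ is an ideal and the decomposition is unique. For (2), note that $\cD(P_{A^c}TP_A)=P_{A^c}\cD(T)P_A=0$, and that the idempotents of $Z(X)$ are the band projections.

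If $T\ge0$, the operators $T_j$ in the proof of Theorem~\ref{thm:main} satisfy $0\le T_j\le T$, so $0\le\cD(T)\le T$. Hence on $\Lr(X)$ the map $\cD$ is an idempotent between zero and the identity, which makes it a band projection \cite[Theorem 1.44]{AB}. Its range is $Z(X)$, and (3) follows.
\end{proof}

\begin{cor}\label{cor:compl}
No infinite dimensional complemented subspace of $X$ has an unconditional basis. In particular, no infinite disjoint sequence of non-zero vectors in $X$ has a complemented closed span.
\end{cor}

\begin{proof}
Otherwise there are projections $Q_F$ on $X$, for $F\subseteq\N$, such that $Q_F$ has rank $|F|$ when $F$ is finite, has infinite rank otherwise, and $Q_FQ_G=Q_{F\cap G}$. Write $\cD(Q_F)=P_{A_F}$. The set $A_F$ is null exactly when $Q_F$ is compact, that is, when $F$ is finite. Let $F$ range over an uncountable family of infinite sets with pairwise finite intersections. Then the $A_F$ are uncountably many subsets of $[0,1]$ of positive measure with pairwise null intersections, which is impossible.
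\end{proof}

\begin{rem}\label{rem:sharp}
Since $q>2$ is arbitrary, $X$ can be taken with cotype as close to $2$ as we wish. However, a non-atomic separable Banach lattice $Y$ with $\cL(Y)=Z(Y)+\cK(Y)$ can have neither cotype $2$ nor non-trivial type. In particular, it cannot be uniformly convex.

Indeed, in either case $Y$ has finite cotype. It can then be represented over a non-atomic probability space so that $L_r\subseteq Y\subseteq L_p$ for some $1\le p\le r<\infty$, with $p>1$ if $Y$ has non-trivial type (see \cite[Section 1.f]{LT} and \cite[p.~14]{JMST}). So a Rademacher sequence spans $\ell_2$ in $Y$, and its span is complemented if $p>1$. If instead $Y$ has cotype $2$, a normalized disjoint sequence in $Y^*$ satisfies an upper $2$-estimate, and so defines a non-compact operator $Y\to\ell_2$.

In both cases some non-compact operator on $Y$ factors through $\ell_2$. Write it as $M_h+K$, and take a non-zero band on which $|h|$ is bounded below. A Fredholm operator on this band factors through $\ell_2$, so the band is isomorphic to $\ell_2$. This is excluded by the proof of Corollary~\ref{cor:compl}, which applies to $Y$.
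\end{rem}

\end{document}
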